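\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fk}{\mathfrak}
\newcommand{\cl}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\jac}{jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pol}{Pol}

\begin{document}

\title[Zimmer's conjecture without property (T)]{Zimmer's conjecture for irreducible lattices without property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Zimmer's conjecture for irreducible lattices in products of simple Lie groups, allowing factors of rank one. We show that a smooth action on a compact manifold of dimension less than that of every flag manifold of the group preserves a Riemannian metric, and is finite unless a compact form can act in that dimension. The bound is sharp. The main step holds in all dimensions and for $C^1$ actions: if derivatives grow at a sufficiently small exponential rate, then the action factors through a compact Lie group.
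\end{abstract}
\maketitle

\section{Introduction}

Zimmer's conjecture predicts that a higher-rank lattice can act on a compact manifold of small dimension only by isometries. It is a nonlinear counterpart of the superrigidity theorems of Margulis \cite{Mar} and Zimmer \cite{Zim}. Margulis' theorem holds for every irreducible lattice in a semisimple group of real rank at least two. The conjecture is usually stated only when each simple factor has rank at least two, and its known cases in high dimension depend on Kazhdan's property (T). This leaves out the irreducible lattices in groups such as $SO(n,1)\times SO(n,1)$ and $SU(n,1)\times SU(n,1)$.

Actions of these lattices on the circle were studied by Ghys \cite{Gh}. For area-preserving actions of non-uniform lattices on surfaces there are the results of Polterovich \cite{Pol} and Franks--Handel \cite{FH}. We know of no earlier finiteness theorem for general smooth actions of such lattices in dimension three or more.

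Much more is known when all factors have higher rank. Brown--Fisher--Hurtado \cite{BFH1,BFH2,BFH3} proved the conjecture without invariant volume for split groups. Brown--Damjanovi\'c--Zhang \cite{BDZ} treated $C^1$ actions in dimension below the rank, and An--Brown--Zhang \cite{ABZ} treated many non-split groups. All of these papers use strong property (T) \cite{La,dlS}. Recently Lee--Miller \cite{LM} proved the volume-preserving conjecture for such lattices, using property (T). The purpose of this paper is to remove property (T). We obtain the sharp dimension bound for all irreducible lattices in non-simple groups.

There are two new ideas. The first is a substitute for strong property (T), valid for representations which act with slow growth on a compactly embedded pair of Hilbert spaces. A long random walk along one factor of $G$ spreads out on $G/\Gamma$, so its operator in the induced representation has few large singular values. A vector which survives this walk, and is moved by a second factor, would produce too many of them. Playing flattening against multiplicity goes back to Sarnak--Xue \cite{SX} and Bourgain--Gamburd \cite{BG}. Here the multiplicity comes from a commuting non-compact group, and a determinant replaces unitarity.

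The second idea is needed because counting resonant roots, as in \cite{BFH1}, gives nothing for a factor of rank one. We show instead that every missing direction of invariance of a measure costs one dimension of the manifold. The argument descends from that of Katok--Spatzier \cite{KaSp}, and from the use of leafwise measures as factors by Einsiedler--Lindenstrauss \cite{EL}. Those arguments need isometric recurrence along a wall, which we do not have. We replace it by the fact that a subexponential cocycle carries too little entropy to disturb the equidistribution of a horospherical subgroup, in the spirit of the entropy criterion of \cite{KV}.

\section{Statement of the main results}

Manifolds have no boundary. For a semisimple Lie group $G$ with Lie algebra $\fk g$, let
\begin{itemize}
\item $v(G)$ be the least codimension of a proper parabolic subalgebra of $\fk g$;
\item $d(G)$ be the least codimension of a proper subalgebra of the compact form of $\fk g_{\mathbb C}$;
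\item $n(G)$ be the least dimension of a non-trivial real representation of $\fk g$.
\end{itemize}
One has $v(G)<n(G)$ by \cite{St}. In the generality of Margulis' theorem the conjecture reads as follows.

\begin{conj}\label{conj}
Let $G$ be a connected semisimple Lie group of real rank at least two, with finite center and no compact factors. Let $\Gamma<G$ be an irreducible lattice acting smoothly on a compact manifold $M$.
\begin{enumerate}
\item If $\dim M<v(G)$, the action preserves a Riemannian metric.
\item If $\dim M<\min\{v(G),d(G)\}$, the action is finite.
\item If $\dim M<n(G)$ and the action preserves a volume density, it preserves a Riemannian metric.
\item If $\dim M<\min\{n(G),d(G)\}$ and the action preserves a volume density, it is finite.
\end{enumerate}
\end{conj}

\emph{Throughout the paper, $G$ is a connected semisimple Lie group with finite center, no compact factors and at least two almost simple factors, $\Gamma<G$ is an irreducible lattice, and $M$ is a compact manifold.} The lattice need not be uniform, and the factors may have any rank.

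\begin{thm}\label{main}
Let $\alpha:\Gamma\to\Diff^\infty(M)$ be a homomorphism. Assume that $\dim M<v(G)$, or that $\dim M\le v(G)$ and $\alpha$ preserves a smooth volume density. Then $\alpha$ preserves a smooth Riemannian metric. If moreover $\dim M<d(G)$, or if $\Gamma$ is not uniform, then $\alpha$ has finite image.
\end{thm}

This proves (1) and (2) of Conjecture \ref{conj} for every non-simple $G$. The action on a flag manifold shows that $v(G)$ cannot be improved. For groups of rank one, $d(G)\le v(G)+1$, so Theorem \ref{main} also proves (4) for all products of such groups. We do not prove (3), or (4) for the remaining groups, in the range $v(G)<\dim M<n(G)$.

\begin{cor}
Let $\alpha$ be a smooth (resp.\ smooth volume-preserving) action of $\Gamma$ on $M$. Let $k\ge2$, and assume one of the following:
\begin{enumerate}
\item $G=SO_0(n,1)^k$, $n\ge4$, and $\dim M<n-1$ (resp.\ $\le n-1$);
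\item $G=SU(n,1)^k$, $n=2$ or $n\ge4$, and $\dim M<2n-1$ (resp.\ $\le 2n-1$);
\item $G=Sp(n,1)^k$, $n\ge2$, and $\dim M<4n-1$ (resp.\ $\le 4n-1$).
\end{enumerate}
Then $\alpha$ has finite image.
\end{cor}

The volume-preserving bounds are sharp as well. For example, some uniform irreducible lattices in $SO_0(n,1)^k$ embed in $SO(n+1)$, and so act on $S^n$.

Our second theorem has no restriction on the dimension. Let $\ell$ be a word length on $\Gamma$. For a $C^1$ action $\alpha$ put
\[
\chi(\alpha)=\limsup_{\ell(\gamma)\to\infty}\frac{1}{\ell(\gamma)}\log\sup_{x\in M}\|D_x\alpha(\gamma)\| .
\]
Thus $\chi(\alpha)=0$ is the \emph{uniform subexponential growth of derivatives} of \cite{BFH1}.

\begin{thm}\label{gap}
There is $\chi_0>0$, depending only on $(\Gamma,\ell)$ and $\dim M$, with the following property. If $\alpha:\Gamma\to\Diff^1(M)$ satisfies $\chi(\alpha)<\chi_0$, then the closure of $\alpha(\Gamma)$ in $\mathrm{Homeo}(M)$ is a compact Lie group. If $\alpha$ is also smooth, then it preserves a smooth Riemannian metric.
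\end{thm}

In particular, a smooth action of $\Gamma$ which is $C^1$ close to an isometric action is itself isometric.

\section{The scheme of Brown, Fisher and Hurtado, and outline of the proof}

We keep the three steps of \cite{BFH1,BDZ}, but the first two need different arguments.

Passing to a finite cover, assume $G=G_1\times\dots\times G_k$ with each $G_i$ almost simple. Let $|g|$ be the distance from $g$ to $e$ in a right-invariant Riemannian metric. Let $\nu$ be the Haar probability measure on $G/\Gamma$. Choose a Borel fundamental domain $D\subset G$ with $|b|\le|b\gamma|$ for all $b\in D$ and $\gamma\in\Gamma$, and put $D_r=\{b\in D:|b|\le r\}$. We use three known facts.
\begin{itemize}
\item[(G1)] $\ell(\gamma)\le C(1+|\gamma|)$ for $\gamma\in\Gamma$ \cite{LMR}.
\item[(G2)] $\nu(D\setminus D_r)\le Ce^{-c_0r}$ for some $c_0>0$ \cite[\S5]{KM}.
\item[(G3)] No $G_i$ has almost invariant vectors in $L^2_0(G/\Gamma)$; see \cite{KeSa} and \cite[\S3]{KM}. Consequently $|\la g\psi,\psi\ra|\le Ce^{-c|g|}\|\psi\|^2_{\rm Sob}$ for smooth $\psi\in L^2_0$ and a suitable Sobolev norm.
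\end{itemize}

\medskip
\noindent{\bf Step 1: Uniform subexponential growth.}

\begin{prop}\label{subexp}
Under the hypotheses of Theorem \ref{main}, $\chi(\alpha)=0$.
\end{prop}

In this step $\alpha$ is smooth. Let $X=(G\times M)/\Gamma$ be the suspension. It is a $G$-space fibering over $G/\Gamma$. Let $E$ be the bundle tangent to the fibers, normed as in \cite{BFH3}. All measures on $X$ below are probability measures projecting to $\nu$. By (G1) and (G2), the cocycles on $E$ and on fiberwise jets of any order are then log-integrable.

Write $G=G_1\times G'$, and let $A=A_1\times A'$ be a connected maximal split torus. Let $N_1<G_1$ and $N<G'$ be maximal unipotent subgroups normalized by $A$. An $A$-ergodic measure has \emph{fiberwise Lyapunov functionals} on $\fk a$, namely those of the cocycle on $E$.

\begin{prop}\label{exist}
Suppose $\chi(\alpha)>0$. After renumbering the factors, there is an $AN$-invariant, $A$-ergodic measure $\mu$ with a fiberwise Lyapunov functional which is non-zero on $\fk a_1$. If $G_1$ has rank at least two, $\mu$ can be taken $N_1$-invariant.
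\end{prop}

\begin{proof}
By \cite[Theorem D]{BFH3}, which allows factors of rank one, there is an $A$-invariant measure projecting to $\nu$ with a positive fiberwise exponent. After renumbering, some $a\in A_1$ has positive top exponent. Averaging along F\o lner sets of an amenable group centralizing $a$, and passing to a limit, preserves the projection to $\nu$ and does not decrease the top exponent of $a$ \cite[\S4]{BFH1}, \cite{BFH3}. We average along $AN$ and take an $A$-ergodic component. By Mautner's lemma the component is still $N$-invariant.

If $G_1$ has higher rank, we add its positive roots in order of decreasing height (compare \cite[\S3]{ABZ}). Let $\beta$ be the next root. Its root group normalizes the unipotent group obtained so far. If some $a\in A_1$ with $\beta(a)=0$ has positive top exponent, we average along this root group, then along $A$, and take an ergodic component. Otherwise all fiberwise functionals restrict on $\fk a_1$ to multiples of $\beta$. By \cite[Proposition 5.1]{BRHW2}, $\mu$ is invariant under the root group of each root not proportional to a fiberwise functional. These groups generate $G_1$, and we are done.
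\end{proof}

Fix such a $\mu$. Call $(a,s)\in A_1\times A'$ \emph{admissible} if:
\begin{itemize}
\item $a$ is regular in $G_1$, $s$ expands $N$, and $as$ is ergodic for $\mu$;
\item for any roots or fiberwise functionals $\lambda,\lambda'$, either $\lambda(s)=0$ or $|\lambda(s)|>2|\lambda'(a)|$.
\end{itemize}
Almost every element of $A$ is ergodic \cite{PS}. So we can make $(a,s)$ and $(a^{-1},s)$ admissible together, with $a$ expanding $N_1$. Put
\[
p(x)=\lim_{j\to\infty}\frac1j\sum_{i<j}\delta_{s^{-i}x},
\]
whenever the vague limit exists. Almost surely this is the $s$-ergodic component of $\mu$ at $x$, and it projects to $\nu$. If $g$ commutes with $s$, then $p(gx)=g_*p(x)$.

Let $\fk h_x$ be the Lie algebra of the stabilizer of $p(x)$ in $G_1$. Then $\fk h_{gx}=\Ad(g)\fk h_x$ for $g\in AG_1$. By Poincar\'e recurrence $\fk h_x$ is normalized by $A$. By ergodicity it is therefore almost everywhere equal to a fixed subalgebra $\fk h$. If $\mu$ is $N_1$-invariant, then $N_1$ normalizes $\fk h$.

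The main result of Step 1 is proved in Section \ref{sec4}.

\begin{prop}\label{dim}
Let $(a,s)$ be admissible and let $\fk u\subset\fk g_1$ be the subalgebra expanded by $a$. Every Lyapunov exponent of $\Ad(a)$ on $\fk u/(\fk u\cap\fk h)$ is a fiberwise exponent of $a$, with at least the same multiplicity.
\end{prop}

We also need the following form of superrigidity, proved in Appendix \ref{appB}.

\begin{prop}\label{super}
Let $\fk l\subset\fk h$ be a semisimple subalgebra containing $\fk a_1$. There is a representation $\rho$ of $\fk l$ on $\R^{\dim M}$ such that, for every coroot $H\in\fk a_1$ of $\fk l$, the fiberwise exponents of $\exp H$ are the eigenvalues of $\rho(H)$, with multiplicities.
\end{prop}

\begin{proof}[Proof of Proposition \ref{subexp}]
Suppose $\chi(\alpha)>0$, and take $\mu$, $a$, $s$, $\fk h$ as above. We show that $\dim M\ge v(G_1)$, with strict inequality if $\alpha$ preserves a volume. This suffices since $v(G_1)\ge v(G)$. Let $\fk u^\pm$ be the subalgebra of $\fk g_1$ expanded by $a^{\pm1}$.

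\emph{Case 1: $\fk h=\fk g_1$.} The representation in Proposition \ref{super} is non-trivial, so $\dim M\ge n(G_1)>v(G_1)$.

\emph{Case 2: for one of the signs, $\fk h\cap\fk u^\pm$ has codimension at least $v(G_1)$ in $\fk u^\pm$.} By Proposition \ref{dim}, $a^{\pm1}$ has at least $v(G_1)$ positive fiberwise exponents. If a volume is preserved, it also has a negative one.

These cases suffice when $G_1$ has higher rank. Indeed, if $0\ne\fk h\ne\fk g_1$, the normalizer of $\fk h$ is a proper subalgebra containing $\fk a_1\oplus\fk n_1$. It lies in a proper parabolic subalgebra $\fk q$ \cite{Wi}, and $\fk u^-$ maps onto $\fk g_1/\fk q$. So we are in Case 2.

\emph{Case 3: $G_1$ has rank one, $\fk h\ne\fk g_1$, and $\fk h$ meets both $\fk u^+$ and $\fk u^-$ non-trivially.} The only proper parabolic subalgebras containing $\fk a_1$ are the normalizers of $\fk u^\pm$, and $\fk h+\fk a_1$ lies in neither. By the Borel--Tits theorem its algebraic hull is reductive. Hence its derived algebra $\fk l\subset\fk h$ is semisimple, and $\fk l\cap\fk u^\pm=\fk h\cap\fk u^\pm$. Since $\fk a_1$ acts on $\fk l$ by non-zero inner derivations and $G_1$ has rank one, $\fk a_1\subset\fk l$.

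Let $\beta$ be the indivisible positive root. For $j=1,2$ let $l_j$ and $c_j$ be the dimension and codimension of $\fk l^{j\beta}$ in $\fk g_1^{j\beta}$. Then $v(G_1)=l_1+l_2+c_1+c_2$. Also $c_1>0$, because $\fk g_1^{\pm\beta}$ generate $\fk g_1$.

Let $d_j=d_{-j}$ be the multiplicity of the weight $j\beta$ in $\rho$. Proposition \ref{dim} gives $d_j\ge c_j$ for $j=1,2$. In particular there is a non-zero vector $w$ of weight $\beta$. Each non-zero $Y\in\fk l^{-j\beta}$ belongs to an $\fk{sl}_2$-triple with neutral element in $\fk a_1$, so $\rho(Y)w\ne0$. Therefore $d_0\ge l_1$ and $d_1\ge l_2$, and
\[
\dim M\ge d_0+2d_1+2d_2\ge l_1+(l_2+c_1)+2c_2\ge v(G_1).
\]
Equality would force $c_2=0$ and $c_1=l_2$. Then $c_1=\dim\fk g_1^{2\beta}\in\{1,3,7\}$ would be odd. But for an $\fk{sl}_2\subset\fk l$ attached to $2\beta$, the spaces $\fk g_1^\beta$ and $\fk l^\beta$ are the weight one spaces of orthogonal representations. Both have even dimension, so $c_1$ is even. Thus $\dim M>v(G_1)$.
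\end{proof}

\medskip
\noindent{\bf Step 2: Averaging without property (T).}

This step uses no assumption on $\dim M$. Its main result is proved in Section \ref{sec5}.

\begin{prop}\label{avg}
There are $C_0>0$ and probability measures $\omega_t$ on $\Gamma$, $t\ge1$, supported in $\{\ell\le C_0t\}$, such that for every $\kappa>0$ there are $\e_0,c>0$ with the following property.

Let $\cl H_1\subset\cl H_0$ be separable Hilbert spaces such that the inclusion is compact, with $m$-th singular value $O(m^{-\kappa})$. Let $\pi$ be a representation of $\Gamma$ on $\cl H_0$ preserving $\cl H_1$, with $\|\pi(\gamma)\|=O(e^{\e_0\ell(\gamma)})$ on both spaces. Then for every $\varphi\in\cl H_1$ there is a $\Gamma$-invariant $\bar\varphi\in\cl H_0$ with
\[
\|\pi(\omega_t)\varphi-\bar\varphi\|_{\cl H_0}=O(e^{-ct}).
\]
\end{prop}

Given this, Theorem \ref{gap} follows much as in \cite{BFH1,BDZ}.

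\begin{proof}[Proof of Theorem \ref{gap}]
Let $d=\dim M$ and $\chi(\alpha)<\chi_0$, with $\chi_0$ small. Elements of the support of $\omega_t$ are bi-Lipschitz with constant $L_t=Ce^{C_0\chi_0t}$.

Apply Proposition \ref{avg} to $H^1(M\times M)\subset L^2(M\times M)$ and the distance function $\dist$. The averages $\varphi_t$ are distances, and $L_t^{-1}\dist\le\varphi_t\le L_t\dist$. An $L$-Lipschitz function $\psi$ on $M\times M$ which vanishes somewhere satisfies $\|\psi\|_\infty^{d+1}\le CL^d\|\psi\|_2$. Apply this to $\varphi_{t+1}-\varphi_t$. For small $\chi_0$ we find that $\varphi_t$ converges uniformly to an invariant function $\bar\varphi$, at rate $e^{-c't}$ with $c'=c/(2d+2)$. Hence
\[
L_t^{-1}\dist-Ce^{-c't}\le\bar\varphi\le L_t\dist+Ce^{-c't}\qquad\text{for all }t .
\]
Optimizing in $t$ gives $C^{-1}\dist^{1/b}\le\bar\varphi\le C\dist^{b}$, where $b\to1$ as $\chi_0\to0$. So $\alpha(\Gamma)$ is uniformly $b^2$-H\"older, and its closure is a compact group of $b^2$-H\"older homeomorphisms. Such a group is a Lie group once $b^2>d/(d+1)$, by \cite{RS,Mal}; see \cite[Lemma 1]{BDZ}.

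Now let $\alpha$ be smooth. The $C^r$ norms of $\alpha(\gamma)$ grow at rate at most $C(r)\chi_0$ \cite[Lemma 6.4]{FM}. Fix $r>d/2$, and apply Proposition \ref{avg} to the Sobolev spaces $H^{r+1}\subset H^r$ of symmetric two-tensors and a smooth metric $g$. The limit $\bar g$ is invariant and continuous. It satisfies $\bar g\ge(L_t^{-2}-Ce^{-ct})g$ for all $t$, so it is positive definite when $\chi_0$ is small. Then $\chi(\alpha)=0$, and the proposition applies for every $r$ with the same $\omega_t$. Hence $\bar g$ is smooth.
\end{proof}

\medskip
\noindent{\bf Step 3: Superrigidity with compact codomain.}

\begin{proof}[Proof of Theorem \ref{main}]
The invariant metric is given by Proposition \ref{subexp} and Theorem \ref{gap}. We finish as in \cite{BFH1}. Let $K$ be the closure of $\alpha(\Gamma)$ in the isometry group, and suppose $K$ is infinite. Margulis' theorems \cite{Mar} apply to all irreducible lattices in rank at least two. They show that $\Gamma$ is uniform, and that $K^\circ$ is a product of compact forms of simple factors of $\fk g_{\mathbb C}$. A non-trivial orbit of $K^\circ$ has dimension at least $d(G)$, so $\dim M\ge d(G)$.
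\end{proof}

\section{Proof of Proposition \ref{dim}}\label{sec4}

Put $f=as$ and $U=\exp\fk u$. Let $E^+\subset E$ be the sum of the Lyapunov spaces with $\lambda(s)>0$. Let $E^c$ be the sum of those with $\lambda(s)=0<\lambda(a)$. We use Pesin theory for the group $\la a,s\ra\cong\Z^2$. For non-compact $X$ this is developed in \cite{BRHW1} and applied to suspensions in \cite{BRHW2}. Through almost every $x$ pass three manifolds:
\begin{itemize}
\item the unstable manifold $W(x)$ of $f$, tangent to $\fk u\oplus\fk n\oplus E^c\oplus E^+$;
\item the unstable manifold $W^+(x)$ of $s$, tangent to $\fk n\oplus E^+$, which by admissibility is a strong unstable manifold of $f$;
\item the coarse Lyapunov manifold $W^c(x)$, tangent to $\fk u\oplus E^c$.
\end{itemize}
The group $UN$ acts freely on almost every one of its orbits in $G/\Gamma$. So $W(x)$ is the product of $UN$ and the fiberwise unstable manifold $W^F(x)$.

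A measurable partition $\eta$ is \emph{increasing} if $f^{-1}\eta$ refines $\eta$. It is \emph{subordinate} to a foliation if its atoms are almost surely bounded subsets of leaves and neighborhoods of their typical points. Each of $W,W^+,W^c$ has increasing subordinate partitions. The number $H_\mu(f^{-1}\eta\mid\eta)$ depends only on the foliation; call it $h,h^+,h^c$ respectively. By \cite{LY} and \cite[Part II and Theorem 13.1]{BRHW1},
\begin{equation}\label{LY}
h_\mu(f)=h=h^++h^c<\infty .
\end{equation}
Fix an increasing partition $\xi$ of $G/\Gamma$ subordinate to the $UN$-orbits. Fix also an increasing partition $\eta$ subordinate to $W$ which refines $\xi$.

\subsection{Normal forms}

Let $V=\bigoplus V_\lambda$ be a vector space graded by the exponents of $a$ on $E^c$, with their multiplicities. Let $\Delta$ act on $V_\lambda$ by $e^\lambda$, and give the coordinates on $V_\lambda$ weight $\lambda$. Let $\cl S$ be the Lie group of polynomial automorphisms of $V$ whose $V_\lambda$-components have weighted degree at most $\lambda$. It contains the translations. Let $\cl R<\cl S$ be the centralizer of $\Delta$, a linear algebraic group. For $R\in\cl R$ put $|R|=\log\max(\|R\|,\|R^{-1}\|)$, using its action on polynomials of weighted degree at most the largest weight.

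\begin{lemma}\label{nf}
For almost every $x$, the space $\overline W(x)$ of strong unstable leaves in $W(x)$ is a manifold, and the quotient map $q$ sends $W^c(x)$ diffeomorphically onto it. There are measurably varying charts $\Theta_x:U\times V\to\overline W(x)$, with $\Theta_x(e,0)=q(x)$ and $\Theta_x(u,v)=u\Theta_x(e,v)$, such that the following hold on a conull set.
\begin{enumerate}
\item If $x'\in Nu'W^F(x)$ with $u'\in U$, then $\Theta_{x'}(u,v)=\Theta_x(uu',Sv)$ for some $S\in\cl S$.
\item In the charts at $x$ and $gx$, an element $g=a^js^ln$ with $n\in N$ acts by
\[(u,v)\mapsto(a^jua^{-j},\Delta^jR(g,x)v),\qquad R(g,x)\in\cl R .\]
\item $|R(s^j,\cdot)|/j\to0$ in measure. For every $\e>0$ there is a set $\Sigma$ of positive measure, with return times under $f$ at least $1/\e$, such that $|R(f^j,x)|\le\e j$ whenever $j>0$ and $x,f^jx\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
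We use the theorem of Kalinin--Sadovskaya \cite[Theorems 2.3 and 2.5]{KaSa}; see also \cite{BEFR}. It gives global charts on unstable leaves in which $f$, the maps commuting with $f$, and the transitions between points of a leaf are all sub-resonance polynomials. The charts are unique up to such polynomials. Only temperedness of derivatives is used, so the theorem applies to $X$.

The product of exponential coordinates on $UN$ and a normal form chart on $W^F(x)$ is a normal form chart on $W(x)$. By uniqueness, the maps between fiberwise leaves induced by elements of $UN$ are also sub-resonance polynomials. The exponents on $E^+$ exceed those on $E^c$. So the $E^c$-components of these polynomials involve only the $E^c$-variables, and the strong unstable leaves in $W^F(x)$ are the translates of $E^+$. Passing to the quotient gives charts satisfying (1), in which $a$, $s$ and $N$ act on $V$ through $\cl S$. The restriction of $q$ to $W^c(x)$ is a diffeomorphism near $x$. It is so globally because $f^{-1}$ contracts both sides.

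Let $\Pol_x$ be the space of polynomials on $\Theta_x(\{e\}\times V)$ which vanish at $q(x)$ and have weighted degree at most the largest weight. The bundle $\Pol$ is an invariant subquotient of a bundle of fiberwise jets, so Oseledets' theorem applies to it. The filtration by weighted degree is invariant. On its piece of degree $\lambda$, pullback by $a$ has the single exponent $\lambda$, and pullback by $s$ has exponent $0$. Hence the Oseledets spaces $\Pol^\lambda$ split this filtration, and they are compatible with products.

Choose new coordinates $y_i\in\Pol^{\lambda_i}_x$, measurably in $x$, with independent differentials at $q(x)$. They differ from the old ones by an element of $\cl S$, and $\Pol^\lambda_x$ is spanned by their monomials of weight $\lambda$. The maps $a$, $s$ and $n\in N$ commute with $a$, so they preserve each $\Pol^\lambda$. This gives (2). After removing $\Delta^j$, the cocycle on $\Pol$ has zero exponents. This gives (3), with $\Sigma$ a subset of a Pesin set on which the basis of monomials and its dual are bounded.
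\end{proof}

\subsection{Transverse measures}

Let $\mu^c_x$ be the leafwise measure of $\mu$ on $W^c(x)$, defined up to a scalar. The next lemma is an analogue of the product lemma of \cite{EK}. It is proved in Appendix \ref{appA}.

\begin{lemma}\label{hol}
For $x,x'$ in a conull set with $x'\in W(x)$, the measures $q_*\mu^c_x$ and $q_*\mu^c_{x'}$ are proportional.
\end{lemma}

Let $\cl M$ be the compact space of measures on $X$ of mass at most one. Let $\tau_x$ be the image of $\mu_x^c$ under
\[
z\mapsto(\Theta_x^{-1}q(z),\,p(z))\in U\times V\times\cl M,
\]
again up to a scalar. For $u'\in U$ and $S\in\cl S$, write $(u',S)$ for the map $(u,v,\sigma)\mapsto(uu',Sv,\sigma)$. The function $p$ is constant on $W^+$-leaves. So Lemmas \ref{nf} and \ref{hol} give
\begin{equation}\label{tau1}
\tau_x=(u',S)_*\tau_{x'}\quad\text{in the situation of Lemma \ref{nf}(1)},
\end{equation}
and, for $j\in\Z$ and $n\in N$,
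\begin{equation}\label{tau2}
\tau_{f^jnx}\text{ is the image of }\tau_x\text{ under }(u,v,\sigma)\mapsto(a^jua^{-j},\Delta^jR(f^jn,x)v,a^j_*\sigma).
\end{equation}

Let $Z_x$ be the closed group of maps $(u',S)$ which preserve $\tau_x$ up to a scalar. Let $\fk u'_x$ be the projection of its Lie algebra to $\fk u$. Then $\fk u'_{fx}=\Ad(a)\fk u'_x$. By recurrence and ergodicity, $\fk u'_x$ is almost everywhere equal to one $\Ad(a)$-invariant subalgebra $\fk u'$. Put $U'=\exp\fk u'$.

\subsection{Two entropy estimates}

We show that $\fk u'=\fk u$. Take $\e$ and $\Sigma$ as in Lemma \ref{nf}(3). Let $\Omega\subset\cl R$ be a compact neighborhood of the identity, with normalized right Haar measure. Extend $f$ to $X\times\Omega^\Z$ by the Bernoulli shift, and define
\[
Y(x,\theta)=(e,\theta_0)_*\tau_x\ \text{ if }x\in\Sigma,\qquad Y(x,\theta)=*\ \text{ otherwise}.
\]
The noise $\theta_0$ prevents the choice of chart from carrying information. Let $\cl F$ be the $f$-invariant $\sigma$-algebra generated by $Y$. Let $\cl B\subset\cl X$ be the $\sigma$-algebras of $G/\Gamma$ and $X$. We write $h(\cdot\mid\cdot)$ for relative entropy of $f$, and $I$ for mutual information. Put $\jac(\fk w)=\log\det\Ad(f)|_{\fk w}$.

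\begin{lemma}\label{upper}
$h(\cl B\mid\cl F)\le\jac(\fk u'\oplus\fk n)$.
\end{lemma}

\begin{proof}
For an invariant $\sigma$-algebra $\cl G$ put $e(\cl G)=H(f^{-1}\eta\mid\eta\vee\cl G)$. We claim that
\begin{equation}\label{rel}
e(\cl G)=h(\cl X\mid\cl G).
\end{equation}
The inequality $\le$ holds for any increasing $\eta\subset\cl X$. For the converse we may assume, by monotone approximation, that $\cl G$ is generated by a finite partition $\cl Q$. Write $\cl Q_i^j=\bigvee_{l=i}^jf^{-l}\cl Q$. The chain rule gives
\[
j\,I(f^{-1}\eta;\cl Q_{-m}^{m}\mid\eta)\le I(f^{-j}\eta;\cl Q_{-m}^{j+m}\mid\eta)\le I(\cl X;\cl Q_{-m}^{j+m}).
\]
Divide by $j$, and let $j\to\infty$ and then $m\to\infty$. We obtain
\[
h-e(\cl G)\le h(\cl G)-h(\cl G\mid\cl X)=h(\cl X)-h(\cl X\mid\cl G).
\]
Since $h=h(\cl X)$ by \eqref{LY}, this proves \eqref{rel}.

Next,
\[
j\,e(\cl F)=H(f^{-j}\xi\mid\eta\vee\cl F)+\sum_{i=1}^{j}H(f^{-1}\eta\mid\eta\vee f^{-i}\xi\vee\cl F).
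\]
The partitions $f^{-i}\xi$ increase to $\cl B$, so the terms of the sum tend to $e(\cl B\vee\cl F)$. By \eqref{rel},
\begin{equation}\label{AR}
\lim_{j\to\infty}\tfrac1jH(f^{-j}\xi\mid\eta\vee\cl F)=e(\cl F)-e(\cl B\vee\cl F)=h(\cl B\mid\cl F).
\end{equation}

Let $(x,\theta)$ and $(x',\theta')$ be typical points in one atom of $\eta\vee\cl F$, and write $x'\in Nu'W^F(x)$. The two orbits visit $\Sigma$ at the same times, with the same values of $Y$. By \eqref{tau2}, $\tau_{x'}=(e,R)_*\tau_x$ for some $R\in\cl R$. By \eqref{tau1}, $(u',SR)\in Z_x$. The group $Z_x$ has countably many components. So the conditional measure on the atom projects to countably many $U'N$-orbits in $G/\Gamma$.

Let $\xi'$ be the partition of the atoms of $\xi$ into $U'N$-orbits. Let $\phi>0$ be the conditional measure of $\xi'(x)$ given $\eta\vee\cl F$. Then $\phi\circ f^j$ is the conditional measure of $\xi'(x)$ given $f^{-j}\eta\vee\cl F$, and this tends to $1$ by martingale convergence. As $f$ preserves the measure, $\phi=1$. Thus $\eta\vee\cl F$ refines $\xi'$, and
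\[
H(f^{-j}\xi\mid\eta\vee\cl F)\le H_\nu(f^{-j}\xi'\mid\xi')=j\,\jac(\fk u'\oplus\fk n).
\]
The last equality is the entropy formula for Haar measure \cite[\S9]{MT}. Combine this with \eqref{AR}.
\end{proof}

\begin{lemma}\label{lower}
$h(\cl B\mid\cl F)\ge\jac(\fk u\oplus\fk n)-C\e\log(1/\e)$ for small $\e$, with $C$ independent of $\e$.
\end{lemma}

\begin{proof}
Let $\cl P$ be a finite partition of $G/\Gamma$ with compact, piecewise smooth boundary. The entropies of such partitions approximate $h(\cl B)\ge\jac(\fk u\oplus\fk n)$. Put $\cl P^t=\cl P_0^{t-1}$ and $Y^t=(Y\circ f^j)_{0\le j<t}$. Approximating $Y$ by finite partitions shows that $h(\cl P\mid\cl F)\ge\limsup\frac1tH(\cl P^t\mid Y^t)$. So it suffices to prove
\begin{equation}\label{goal}
H(\cl P^t\mid Y^t)\ge H(\cl P^t)-C\e\log(1/\e)\,t-o(t).
\end{equation}

Fix a bounded open set $N_0\subset N$. Choose independently $x$ with law $\mu$, an element $n$ uniform in $s^TN_0s^{-T}$, and the noise $\theta$. Here $T=C_1t$, with $C_1$ a large integer. The point $z=nx$ has law $\mu$, so we may evaluate \eqref{goal} at $(z,\theta)$.

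We first show that
\begin{equation}\label{equi}
H(\cl P^t(z)\mid x)\ge H(\cl P^t)-o(t).
\end{equation}
Each atom $P$ of $\cl P^t$ satisfies $\nu(gP\triangle P)\le Ce^{Ct}|g|$. Smoothing at an exponentially small scale, we approximate $1_P$ in $L^2$ to within $(2\,\#\cl P)^{-t}$ by a function of Sobolev norm $e^{O(t)}$. For independent choices $n,n'$ we have $|n^{-1}n'|\ge cT$ outside an event of probability $O(e^{-cT})$. By (G3), if $C_1$ is large, then
\[
\|\mathbb E_n1_P(n\,\cdot)-\nu(P)\|_2\le C(2\,\#\cl P)^{-t}.
\]
Summing over $P$, the law of $\cl P^t(z)$ given $x$ is on average within $C2^{-t}$ of its unconditional law in total variation. This gives \eqref{equi}.

Let $J=\{j_1<j_2<\cdots\}$ be the set of times in $[0,t)$ at which $f^jz\in\Sigma$. Put
\[
\Lambda_i=\theta_{j_i}R(f^{j_i}n,x)\in\cl R .
\]
The noise commutes with $\Delta$. So by \eqref{tau2}, $Y^t(z,\theta)$ is a function of $x$, $J$ and $\Lambda=(\Lambda_i)$. It remains to show that $J$ and $\Lambda$ say little about $n$.

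The gaps in $J$ are at least $1/\e$, so $H(J)\le C\e\log(1/\e)t+O(1)$. Writing $n=s^Tn_0s^{-T}$, we have
\[
R(n,x)=R(s^T,n_0s^{-T}x)\,R(n_0,s^{-T}x)\,R(s^{-T},x).
\]
By Lemma \ref{nf}(3), $|R(n,x)|=o(t)$ in probability. The law of $R(f^{j_1},z)$ is tight. Hence the event $\cl E=\{|R(f^{j_1}n,x)|\le\e t\}$ has probability tending to one.

Let $B(r)=\{R:|R|\le r\}$. Since $\cl R$ is algebraic, $\Omega B(r)\Omega^{-1}$ has Haar measure at most $Ce^{Cr}$. Condition on $x$, $J$ and $\cl E$. Then
\[
\Lambda_1\in\Omega B(\e t),\qquad \Lambda_{i+1}\in\Omega B(\e(j_{i+1}-j_i))\Omega^{-1}\Lambda_i .
\]
If $n$ is also given, the $\Lambda_i$ are independent and uniform on right translates of $\Omega$. Comparing differential entropies for right Haar measure, we get
\[
I(n;\Lambda\mid x,J,\cl E)\le C(\e t+1)+\sum_iC\big(\e(j_{i+1}-j_i)+1\big)\le C'(\e t+1).
\]
The atom $\cl P^t(z)$ is a function of $(n,x)$. Hence, given $x$ and $J$, its mutual information with $\Lambda$ on $\cl E$ obeys the same bound. The complement of $\cl E$ contributes at most $\log2+o(1)\,t\log\#\cl P$. Together with \eqref{equi}, this proves \eqref{goal}.
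\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{dim}]
Letting $\e\to0$ in Lemmas \ref{upper} and \ref{lower} gives $\fk u'=\fk u$. Identify $W^c(x)$ with $U\times V$, so that $Z_x$ acts on it. By \eqref{tau1}, this group of transformations depends only on the leaf. Each $g\in Z_x$ satisfies $p(gz)=p(z)$ for $\mu^c_x$-almost every $z$. By Fubini's theorem, for almost every $x$,
\begin{equation}\label{fub}
p(gx)=p(x)\quad\text{for Haar almost every }g\in Z_x .
\end{equation}

Let $T_x\subset\fk u\oplus E^c_x$ be the tangent space at $x$ of the orbit $Z_xx$. It is an $a$-invariant subbundle, and it projects onto $\fk u$. A vector in $T_x\cap\fk u$ comes from a one-parameter subgroup $g_t=(u_t,S_t)$ of $Z_x$ with $S_t0=0$. For $g\in Z_x$ we then have $gg_tx=u_t\cdot gx$, where the dot denotes the action of $G$ on $X$. Choose $g$ such that \eqref{fub} holds for both $g$ and $gg_t$. This gives $(u_t)_*p(x)=p(x)$. Hence $T_x\cap\fk u\subset\fk h$.

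Thus $T_x/(T_x\cap\fk u)$ embeds in $E^c_x$ and maps onto $\fk u/(\fk u\cap\fk h)$, both $a$-equivariantly. The proposition follows.
\end{proof}

\section{Proof of Proposition \ref{avg}}\label{sec5}

\subsection{The induced representation}

By (G1) we may assume $\|\pi(\gamma)\|\le Ce^{\e|\gamma|/2}$ on both spaces, where $\e\le c_0/4$ is a fixed multiple of $\e_0$. We write $a\lesssim b$ if $a\le Ce^{C'\e t}b$, where $C'$ depends only on $G$, $\Gamma$ and $\kappa$. In particular $C'$ does not depend on $\e$.

A \emph{section} is a measurable map $v:G\to\cl H_1$ with
\[
v(g\gamma)=\pi(\gamma)^{-1}v(g),\qquad \|v\|_\e:=\sup_ge^{-\e|g|}\|v(g)\|<\infty .
\]
A \emph{dual section} is a measurable map $w:G\to\cl H_0^*$ with $w(g\gamma)=\pi(\gamma)^*w(g)$ and $\|w\|_\e<\infty$. The group $G$ acts on both by $(hv)(g)=v(h^{-1}g)$, and $\|hv\|_\e\le e^{\e|h|}\|v\|_\e$. The pairing
\[
\la v,w\ra=\int_D\la v(b),w(b)\ra\,d\nu(b)
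\]
is $G$-invariant. By (G2) it is bounded by $C\|v\|_\e\|w\|_\e$, and the part of the integral outside $D_r$ is bounded by $Ce^{-c_0r/2}\|v\|_\e\|w\|_\e$. For smooth $v$, let $\|v\|_{\e,2}$ be the largest $\e$-norm of its derivatives of order at most two along a basis of $\fk g$.

Fix smooth, symmetric, compactly supported probability densities $\sigma_i$ on $G_i$. Write $\sigma_i^t$ for convolution powers, and put $\sigma=\sigma_1\otimes\dots\otimes\sigma_k$. By (G3), each $\sigma_i$ has norm at most $e^{-c_1}<1$ on $L^2_0(G/\Gamma)$.

\subsection{Averaging along one factor gives invariance under another}

\begin{lemma}\label{key}
There is $c_2>0$, independent of $\e$, such that for $i\ne j$, for $Y\in\fk g_i$, and for smooth $v,w$,
\[
|\la Y\sigma_j^t*v,w\ra|\lesssim e^{-c_2t}\,\|Y\|\,\|v\|_{\e,2}\|w\|_{\e,2}.
\]
\end{lemma}

\begin{proof}
Normalize $\|v\|_{\e,2}=\|w\|_{\e,2}=1$. Conjugates of a root vector span $\fk g_i$. So we may assume that $Y$ is nilpotent and $[H,Y]=Y$ for some $H\in\fk g_i$. Put $u_x=\exp(xY)$, so that $|u_x|\le C\log(2+|x|)$, and set
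\[
F(x)=\la u_xY\sigma_j^t*v,w\ra .
\]
We must bound $F(0)$. Let $n=\lceil e^{\vartheta t}\rceil$, where $\vartheta\in(0,1)$ is small and will be chosen independently of $\e$.

\emph{An almost diagonal matrix.} We have $x\,u_xY=Hu_x-u_xH$, and $H$ commutes with $\sigma_j$. Therefore
\[
xF(x)=-\la u_x\sigma_j^t*v,Hw\ra-\la u_x\sigma_j^t*Hv,w\ra .
\]
So $|F(x)|\lesssim1/|x|$ for $0<|x|\le n^3$. For $1\le p\le n$ put
\[
x_p=pn^2,\qquad v_p=u_{x_p}Yv,\qquad w_p=u_{x_p}w .
\]
Then $\|v_p\|_\e,\|w_p\|_\e\lesssim1$, and
\begin{equation}\label{diag}
|\la\sigma_j^t*v_p,w_q\ra-F(0)\delta_{pq}|\lesssim n^{-2}.
\end{equation}

\emph{Smoothing and truncation.} The matrix $\Ad(u_x)$ is polynomial in $x$. So the first derivatives of $v_p$ have $\e$-norm $\lesssim n^{C}$. Let $\phi$ be a probability density on $G$, supported in the ball of radius $\delta=n^{-C_2}$ and bounded by $C\delta^{-\dim G}$. Let $r=C_2\log n$ and $\Phi=\sigma_j^t*\phi$.

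For a large constant $C_2$, the estimate \eqref{diag} remains true if we replace $\sigma_j^t$ by $\Phi$ and cut $v_p$ off to $D_r\Gamma$. We require $\vartheta$ to be so small that $r\le t$ for large $t$. Convolution by $\Phi$ after this cut-off is an operator
\[
T:L^2(D_r;\cl H_1)\to L^2(D;\cl H_0)
\]
with kernel
\[
K(b,b')=\sum_{\gamma\in\Gamma}\Phi(b\gamma^{-1}b'^{-1})\,\pi(\gamma)^{-1}.
\]
The matrix $B=(\la Tv_p,w_q\ra)_{p,q}$ differs from $F(0)\,\mathrm{Id}$ by $\lesssim n^{-1}$ in operator norm. Hence
\begin{equation}\label{det1}
|F(0)|\lesssim|\det B|^{1/n}+n^{-1}.
\end{equation}

\emph{The singular values of $T$.} In a non-zero term of $K(b,b')$, the definition of $D$ gives $|b|\le|b\gamma^{-1}|\le r+Ct$. So $|\gamma|\le Ct$. Since $\Phi\ge0$,
\begin{equation}\label{dom}
\|K(b,b')\|_{\cl H_1\to\cl H_1}\lesssim k(b,b'):=\sum_\gamma\Phi(b\gamma^{-1}b'^{-1}).
\end{equation}
Here $k$ is the kernel of $\Phi$ on $L^2(G/\Gamma)$, an operator of norm one.

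For $b'\in D_r$, the function $k(\cdot,b')$ is obtained by applying $\sigma_j^t$ to a probability density on $G/\Gamma$. That density is at most
\[
C\delta^{-\dim G}\,\#\{\gamma:|\gamma|\le2r+2\}\le Cn^{C_3}.
\]
Thus $\|k(\cdot,b')\|_2^2\le1+Ce^{-2c_1t}n^{C_3}$. We now fix $\vartheta$ so that also $C_3\vartheta\le2c_1$. Then $\|k\|_{L^2(D\times D_r)}\le C$.

Write the inclusion $\cl H_1\to\cl H_0$ as the sum of a bounded operator of rank at most $\sqrt n$ and an operator of norm $O(n^{-\kappa/2})$. This splits $T$ as $T_1+T_2$. By \eqref{dom},
\[
\|T_1\|_{\rm HS}\lesssim n^{1/4},\qquad\|T_2\|\lesssim n^{-\kappa/2}.
\]
So the $n$ largest singular values $s_1,\dots,s_n$ of $T$ satisfy
\begin{equation}\label{sv}
(s_1\cdots s_n)^{1/n}\le\frac{s_1+\dots+s_n}{n}\le\frac{\|T_1\|_{\rm HS}}{\sqrt n}+\|T_2\|\lesssim n^{-1/4}+n^{-\kappa/2}.
\end{equation}

\emph{Conclusion.} We have $\det B=\la(\wedge^nT)(v_1\wedge\dots\wedge v_n),\,w_1\wedge\dots\wedge w_n\ra$. By Hadamard's inequality,
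\[
|\det B|\le s_1\cdots s_n\prod_p\|v_p\|_{L^2(D)}\|w_p\|_{L^2(D)} .
\]
The $L^2$ norms are $\lesssim1$ by (G2). Now \eqref{det1} and \eqref{sv} prove the lemma, with $c_2=\vartheta\min(1/4,\kappa/2)$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{avg}]
Write $g=b\,\gamma(g)$ with $b\in D$, so that $|\gamma(g)|\le2|g|$. For $\varphi\in\cl H_1$ define sections
\[
v_0(g)=\pi(\gamma(g))^{-1}\varphi,\qquad v_t=\sigma^t*v_0 .
\]
For any $j$ we can write $v_t=\sigma_j^{t-1}*v$, where $v=\sigma*\prod_{i\ne j}\sigma_i^{t-1}*v_0$ satisfies $\|v\|_{\e,2}\lesssim1$. Given $Y\in\fk g_i$, choose $j\ne i$ and apply Lemma \ref{key}. If $\e$ is small enough, then with $c=c_2/2$,
\begin{equation}\label{flat}
|\la Yv_t,w\ra|\le Ce^{-ct}\|Y\|\,\|w\|_{\e,2}\qquad\text{for all }Y\in\fk g .
\end{equation}

For $\zeta\in C_c^\infty(G)$ and $\psi\in\cl H_0^*$, consider the dual section $w(g)=\sum_\gamma\zeta(g\gamma^{-1})\pi(\gamma)^*\psi$. It satisfies $\|w\|_{\e,2}\le C_\zeta\|\psi\|$, and $\la v,w\ra=\int_G\zeta(g)\la v(g),\psi\ra\,dg$ for every section $v$. A function in $C_c^\infty(G)$ with integral zero is a divergence, that is, a finite sum $\sum Y_l\zeta_l$ with $Y_l\in\fk g$ and $\zeta_l\in C^\infty_c(G)$. Integrating by parts and using \eqref{flat}, we get
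\begin{equation}\label{zero}
\Big\|\int_G\zeta\,v_t\Big\|_{\cl H_0}=O(e^{-ct})\qquad\text{whenever }\int_G\zeta=0 .
\end{equation}

Fix a probability density $\zeta_0\in C_c^\infty(G)$, and put $\varphi_t=\int\zeta_0v_t$. Then $\varphi_t=\pi(\omega_t)\varphi$, where $\omega_t$ is the image of $\sigma^t*\zeta_0$ under $g\mapsto\gamma(g)^{-1}$. By (G1), $\omega_t$ is supported in $\{\ell\le C_0t\}$. Finally, for $\gamma\in\Gamma$,
\[
\varphi_{t+1}-\varphi_t=\int(\sigma*\zeta_0-\zeta_0)\,v_t,\qquad
\pi(\gamma)\varphi_t-\varphi_t=\int\big(\zeta_0(\cdot\,\gamma)-\zeta_0\big)\,v_t .
\]
By \eqref{zero}, both are $O(e^{-ct})$. So $\varphi_t$ converges at this rate to an invariant vector.
\end{proof}

\appendix

\section{Proof of Lemma \ref{hol}}\label{appA}

Let $\zeta$ be an increasing partition subordinate to $W^c$ which refines $\eta$. Let $\eta^+$ be the partition of the atoms of $\eta$ into fibers of $q$; it is increasing and subordinate to $W^+$. Write $\mu^\eta_x$ for conditional measures, and put $\bar\mu_x=q_*\mu_x^\eta$. Define
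\[
A_j(x)=(f^{-j}\eta)(x),\qquad C_j(x)=(f^{-j}\zeta)(x),\qquad r_j(x)=\frac{\bar\mu_x(qC_j(x))}{\mu^\zeta_x(C_j(x))}.
\]
Almost surely $r_j>0$. By the ergodic theorem,
\[
\mu^\eta_x(A_j(x))=e^{-jh+o(j)},\quad\mu_x^{\eta^+}(A_j(x))=e^{-jh^++o(j)},\quad\mu_x^\zeta(C_j(x))=e^{-jh^c+o(j)} .
\]

We first show that $r_j\ge e^{-o(j)}$ in probability. Fix $\e>0$. For an atom $A\subset\eta(x)$ of $f^{-j}\eta$, disintegration gives
\[
\mu_x^\eta\{y\in A:\mu^{\eta^+}_y(A)\le e^{-j(h^+-\e)}\}\le e^{-j(h^+-\e)}\bar\mu_x(qA).
\]
At most $e^{j(h+\e)}$ atoms have measure at least $e^{-j(h+\e)}$. It follows that, with probability tending to one,
\[
\bar\mu_x(qA_j(x))\ge e^{-j(h-h^++3\e)} .
\]
Moreover $qA_m(x)\subset qC_0(x)$ with probability tending to one as $m\to\infty$. By invariance, $qA_{j+m}(x)\subset qC_j(x)$ with the same probability. Since $h-h^+=h^c$ by \eqref{LY}, the assertion follows.

Now fix an even integer $m$, and let
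\[
b_i=\mathbb E\big[(r_{(i+1)m}/r_{im})^{1/2}\mid f^{-im}\zeta\big]\le1 .
\]
This is the Hellinger affinity of two distributions on the atoms of $f^{-(i+1)m}\zeta$ inside $C_{im}(x)$. One comes from $\mu^\zeta_x$. The other comes from $\bar\mu_x$, transported by the bijection $q:W^c(x)\to\overline W(x)$. The variable $(r_{lm}/r_0)^{1/2}\prod_{i<l}b_i^{-1}$ has expectation one. With the previous paragraph, this gives $\sum_{i<l}\log(1/b_i)=o(l)$ in probability. So there are arbitrarily large $i$ for which the two distributions are, on average, as close as we wish in total variation.

Apply $f^j$ with $j=im+m/2$. For $y$ outside a set of arbitrarily small measure, we obtain the following. After normalization on $q((f^{m/2}\zeta)(y))$, the measures $q_*\mu_y^{f^j\eta}$ and $q_*\mu^c_y$ give the images of the atoms of $f^{-m/2}\zeta$ masses which are arbitrarily close in $\ell^1$.

As $m\to\infty$, the atoms of $f^{m/2}\zeta$ exhaust the leaves and those of $f^{-m/2}\zeta$ shrink to points. We choose the errors after $m$, and apply the Borel--Cantelli lemma. This gives a sequence $j_l\to\infty$ such that, for almost every $y$, suitable multiples of $q_*\mu_y^{f^{j_l}\eta}$ converge vaguely to $q_*\mu^c_y$. If $y'\in W(y)$, then $y$ and $y'$ lie in the same atom of $f^j\eta$ for all large $j$. So the two limits are proportional. \qed

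\section{Proof of Proposition \ref{super}}\label{appB}

The argument is a variant of Margulis' use of invariant sections \cite{Mar}. Let $\mu'=p(x)$ for a typical $x$. This measure is $s$-ergodic. It is invariant under the simply connected group $L$ with Lie algebra $\fk l$, whose action commutes with $s$. Elements of $A_1$ have the same fiberwise exponents for $\mu'$ as for $\mu$.

Let $\cl A$ be the algebra of $s$-invariant measurable sections of $\mathrm{End}(E)$. By ergodicity it is finite-dimensional, and $L$ acts on it continuously by automorphisms. Let $\cl N$ be its radical. The semisimple algebra $\bar{\cl A}=\cl A/\cl N$ and the group $L$ act on
\[
E'=\bigoplus_{j\ge0}\cl N^jE/\cl N^{j+1}E .
\]
Derivations of $\bar{\cl A}$ are inner. So $L$ acts on $\bar{\cl A}$ by conjugation, through a homomorphism $\rho:L\to\bar{\cl A}^\times$. The formula $g\star v=\rho(g)^{-1}gv$ then defines a second action of $L$ on $E'$, which commutes with $\bar{\cl A}$.

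Let $a=\exp H$ for a coroot $H$. The Oseledets projections $e_\lambda$ of $a$ belong to $\cl A$. They are fixed by $a$, so their images in $\bar{\cl A}$ commute with $\rho(a)$. Let $e\in\bar{\cl A}$ be the product of $e_\lambda$ and the spectral projection of $\rho(a)$ for the eigenvalue $e^{\lambda'}$. Suppose $eE'\ne0$.

The subbundle $eE'$ is invariant under the second action. Let $c(g,x)$ be the logarithm of the absolute determinant of that action on $eE'$, in a measurable trivialization. Then
\[
c(a^{\pm j},\cdot)/j\to\pm(\lambda-\lambda')\,\mathrm{rank}(eE')\quad\text{in measure}.
\]
This limit is unchanged when $a$ is replaced by a conjugate in $L$, by the cocycle identity. But $a$ is conjugate in $L$ to $a^{-1}$, so $\lambda=\lambda'$. The representation $\rho$ on a typical fiber of $E'$ therefore has the required weights. \qed

\end{document}
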